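# Determining an elastic medium from finitely many point sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the density and both Lamé parameters of a smooth isotropic medium in $\mathbb R^3$ are determined by the waves from finitely many explosive point sources. The medium is initially at rest, and the waves are recorded for a finite time on an arbitrarily small open set outside the unknown region. We impose a convexity condition and an illumination condition on one medium, and obtain uniqueness among all smooth media. No smallness or analyticity is assumed. The proof uses Carleman estimates behind the pressure fronts, whose boundary terms cancel after a weighted summation over the sources.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded open set with smooth boundary and connected exterior. By a *medium* we mean a triple $(\lambda,\mu,\rho)$ of smooth functions on $\mathbb R^3$ that take prescribed constant values outside $\Omega$ and satisfy $\rho>0$, $\mu>0$, $3\lambda+2\mu>0$. For $z\notin\overline\Omega$, let $u_z$ be the solution of

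$$\rho\,\partial_t^2u-\operatorname{div}\big(\lambda(\operatorname{div}u)I+\mu(\nabla u+\nabla u^{T})\big)=\delta(t)\nabla\delta_z,\qquad u|_{t<0}=0.\tag{1.1}$$

This is the wave generated by an explosion at $z$. We study the problem of finding the medium from finitely many such waves, observed outside $\Omega$. It is the uniqueness question for a seismic survey with finitely many shots.

We now state our geometric assumptions. Write

$$n_P=\frac{\rho}{\lambda+2\mu}<n_S=\frac\rho\mu,\qquad g_P=n_P\,dx^2,\qquad g_S=n_S\,dx^2 .$$

The geodesics of $g_P$ and $g_S$ are the pressure and shear rays. We assume that

**(H1)** There is a smooth function $f$ near $\overline\Omega$ whose Hessians with respect to $g_P$ and $g_S$ are both positive definite.

Let $z_1,\dots,z_J\notin\overline\Omega$ be the sources, and let $T_j$ be the $g_P$-distance from $z_j$. Off the cut locus of $z_j$, the first arrival from $z_j$ has direction $\omega_j=\nabla T_j/|\nabla T_j|$. A subset of $\mathbb S^2$ is an *$\varepsilon$-net* if every point of $\mathbb S^2$ lies within distance $\varepsilon$ of it. Our second assumption involves an absolute constant $\varepsilon_0>0$, which is fixed in the proof.

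**(H2)** For each $x\in\overline\Omega$, the directions $\omega_j(x)$ of those sources whose cut locus does not contain $x$ form an $\varepsilon_0$-net.

Our main result is the following.

**Theorem 1.1.** *Suppose that the medium $(\lambda,\mu,\rho)$ and the sources $z_1,\dots,z_J$ satisfy (H1)–(H2). Let $\mathcal O\subset\mathbb R^3\setminus\overline\Omega$ be open and non-empty. Then there is $t_*<\infty$ with the following property. If the waves of any medium $(\tilde\lambda,\tilde\mu,\tilde\rho)$ satisfy*
$$\tilde u_{z_j}=u_{z_j}\quad\text{on }(-\infty,t_*)\times\mathcal O,\qquad j=1,\dots,J,$$
*then $(\tilde\lambda,\tilde\mu,\tilde\rho)=(\lambda,\mu,\rho)$.*

We deduce this from a local statement, Theorem 2.3 below, which uses the waves only near their first arrivals.

### 1.1. On the hypotheses

Recall that $(\overline\Omega,g_P)$ is *simple* if its boundary is strictly convex and any two of its points are joined by a unique geodesic, with no conjugate points.

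**Corollary 1.2.** *If $(\overline\Omega,g_P)$ is simple and (H1) holds, then the conclusion of Theorem 1.1 holds for some finite set of sources.*

*Proof.* The metric $g_P$ is constant outside $\Omega$, so $\Omega$ is strictly convex in the Euclidean sense. A slightly larger parallel body $\overline{\Omega'}$ is still simple, and geodesics that leave it never return. Hence $\overline\Omega$ meets the cut locus of no $z\in\partial\Omega'$. The direction at $x$ of the geodesic from $z$ is continuous in $(x,z)\in\overline\Omega\times\partial\Omega'$, and for fixed $x$ it takes every value. Thus any sufficiently dense finite subset of $\partial\Omega'$ satisfies (H2). ∎

For example, if $\Omega$ is a ball, one fixed set of sources works for all media that are $C^2$-close to the homogeneous one, with $f=|x|^2$. In general, the hypotheses do not require closeness to any reference medium.

### 1.2. Previous literature

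Most results on elastic waves use the full Dirichlet-to-Neumann map. Rachele recovered the wave speeds and then the density under geometric restrictions [18, 19]. Stefanov, Uhlmann and Vasy recovered the speeds under convex foliation conditions [22]. Bhattacharyya obtained the density in that setting, away from the set where the pressure speed is twice the shear speed [2]. Uniqueness of smooth Lamé parameters from the full static boundary map is proved in the recent preprint [17].

Results with finitely many measurements go back to Bukhgeim and Klibanov [3]. For elasticity, see Ikehata, Nakamura and Yamamoto [10] and Imanuvilov, Isakov and Yamamoto [11]. These works require known, non-degenerate initial data throughout the unknown region, so they do not apply to a medium at rest.

For scalar waves with zero initial data, a single specially designed source can encode infinitely many experiments [6, 8]. For impulsive sources, Romanov obtained results near a known background [21]. The work closest to ours is that of Rakesh and Salo [20], who recovered a potential from two opposite plane waves. In their proof the boundary terms of two Carleman estimates cancel on a common front. Oksanen, Rakesh and Salo treated variable principal coefficients by using finitely many plane waves together with complementary solutions [15]. Formally determined problems with time-dependent coefficients are studied in [7, 16].

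We take from [3, 20] the idea of recovering the coefficients from a trace of the solution, and from [20] the idea of cancelling boundary terms. In our setting the fronts do not come in matching pairs, no complementary solutions are available, and there are two wave speeds. To our knowledge, Theorem 1.1 is the first global uniqueness result for all three isotropic elastic parameters from finitely many point sources.

### 1.3. Outline of the key ideas

We work near a point where $f$ is maximal on the support of the difference of the media. Each pair of waves is compared in the time $s$ elapsed since the first arrival. After one derivative in $s$ and three along the ray, the difference of the pressure waves on the front is, to leading order, an even polynomial in the ray direction. Its coefficients control the differences of all three parameters.

A Carleman estimate with large parameter $\tau$ has an indefinite boundary term of size $\tau$ on the front. This term is odd in the ray direction, so a positive quadrature rule on the sphere cancels it up to an error of size $\tau^{1/2}$. We then tilt the weight by $K\tau^{-1/2}s$. This costs only a constant factor in the source term, and it creates a positive boundary term of size $K\tau^{1/2}$, which dominates the error when $K$ is large.

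The shear waves cause a further difficulty, since differentiation along pressure rays does not commute well with the shear wave operator. We handle this by first showing that the weighted difference of the media is negligible at frequencies above $\tau^{9/8}$.

## 2. Local form of the main result

### 2.1. The diagonal system and its front solutions

We use the classical reduction of the Lamé system to one with diagonal principal part, as in [5, 10]. Put

$$P=\rho^{-1/2}(\lambda+2\mu)\operatorname{div}u,\qquad r=\operatorname{curl}u,\qquad S=(r,u),\qquad U=(P,S).$$

Away from the source, (1.1) reads

$$\rho\,\partial_t^2u=\nabla(\rho^{1/2}P)-\operatorname{curl}(\mu r)+2\sum_k(\partial_k\mu)\nabla u_k-2(\operatorname{div}u)\nabla\mu .$$

Divide by $\rho$, take the divergence and the curl, and use $\Delta u=\nabla\operatorname{div}u-\operatorname{curl}r$. This gives

$$\begin{aligned}
(n_P\partial_t^2-\Delta)P&=\frac{\Delta\rho}{2\rho}P+2\rho^{-1/2}\sum_{i,k}(\partial_i\partial_k\mu-\delta_{ik}\Delta\mu)\,\partial_iu_k+B_1U,\\
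(n_S\partial_t^2-\Delta)r&=n_S\rho^{-3/2}(2n_P\nabla\mu-\nabla\rho)\times\nabla P+B_2U,\\
(n_S\partial_t^2-\Delta)u&=(n_S-n_P)\rho^{-1/2}\nabla P+B_3U.
\end{aligned}\tag{2.1}$$

Each $B_i$ is a differential operator in $x$, of order one on $S$ and order zero on $P$. The coefficients of $B_1$ are universal smooth functions of the 1-jets of $\rho$ and $\mu$. Those of $B_2$ and $B_3$ may also depend on the 1-jet of $n_P$ and the 2-jet of $\mu$. In particular, second derivatives of $\rho$ enter (2.1) only through $\Delta\rho$.

We abbreviate (2.1) as $(\mathbf n\partial_t^2-\Delta)U=\mathcal AU$, where $\mathbf n=\operatorname{diag}(n_P,n_SI_6)$ and $\mathcal A=\sum_{i=1}^3\mathcal A^i\partial_i+\mathcal A^0$. We also write $\mathcal A(p)=\sum_{i=1}^3 p_i\mathcal A^i$.

**Definition 2.1.** A *front solution* near $x_0$ is a pair $(T,W)$, where $T$ is smooth near $x_0$ and $W(s,x)$ is smooth near $(0,x_0)$ in $\{s\ge0\}$, such that

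- $|\nabla T|^2=n_P$;
- $1_{\{t\ge T(x)\}}W(t-T(x),x)$ solves (2.1) near $(T(x_0),x_0)$;
- the $P$-component of $W(0,\cdot)$ is positive.

For a front solution we write $p=\nabla T$, $X=p\cdot\nabla$ and $W_k=(P_k,S_k)=\partial_s^kW|_{s=0}$. In the coordinates $(s,x)$, with $s=t-T(x)$, the gradient becomes $\nabla-p\,\partial_s$. Hence, with $W_{-1}=W_{-2}=0$,

$$(\mathbf n-n_P)W_{k+2}+\big(2X+\Delta T+\mathcal A(p)\big)W_{k+1}=(\Delta+\mathcal A)W_k,\qquad k\ge-2.\tag{2.2}$$

The next lemma is the classical ray expansion [12]. Its proof is recalled in the appendix.

**Lemma 2.2.** *Let $T$ be the $g_P$-distance from $z\notin\overline\Omega$, and let $x_0\ne z$ lie off the cut locus of $z$. Then, near $(T(x_0),x_0)$, the vector $U$ associated with the third causal time primitive of $u_z$ is given by a front solution $(T,W)$.*

We can now state the local result.

**Theorem 2.3.** *Let $f(x_0)=0$ and $df(x_0)\neq0$. Suppose that two media agree near $x_0$ on $\{f>0\}$, and that $f$ has positive definite Hessian at $x_0$ for both metrics of the first medium. Let $(T_j,W_j)$ and $(\tilde T_j,\tilde W_j)$ be finitely many front solutions near $x_0$ for the respective media, which agree where $f>0$. If the directions of $\nabla T_j(x_0)$ form an $\varepsilon_0$-net, then the media agree near $x_0$.*

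### 2.2. Reduction of Theorem 1.1 to Theorem 2.3

We use two known facts about the Lamé system with smooth time-independent coefficients.

**(a)** The wave front set of a solution of the homogeneous equation is a union of pressure and shear bicharacteristics [4]. For small $t>0$, the wave $u_z$ is the explicit spherical pressure wave. Therefore, in $t>0$, $\operatorname{WF}(u_z)$ is exactly the union of the pressure bicharacteristics issuing from $(0,z)$.

**(b)** Unique continuation holds across hypersurfaces that are non-characteristic for both wave operators [5]. We use its standard global form. Suppose that a solution on $(-\infty,t_*)\times D$ vanishes on $(-\infty,t_*)\times\mathcal O$, and that $x$ is joined to $\mathcal O$ by a path in the open set $D$ of $g_S$-length $l$. Then the solution vanishes near $(t,x)$ for $t<t_*-l$. The case of distributions follows by mollification in time.

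Suppose that the support $\mathcal K\subset\overline\Omega$ of the difference of the media is non-empty. Let $x_0$ maximize $f$ on $\mathcal K$, and normalize $f(x_0)=0$. Critical points of $f$ are strict local minima, and $x_0$ is not isolated in $\mathcal K$. Hence $df(x_0)\ne0$.

Let $x$ be near $x_0$ with $f(x)>0$. By (H1), $f$ increases along the $g_S$-geodesic from $x$ in the direction $\nabla f$, and this geodesic leaves $\overline\Omega$ after a bounded length. So $x$ is joined to $\mathcal O$ in $\mathbb R^3\setminus\mathcal K$ by a path whose length is bounded independently of the second medium. By (b), we can fix $t_*$ so that

$$u_{z_j}=\tilde u_{z_j}\quad\text{for }x\text{ near }x_0,\quad f(x)>0,\quad t<T_j(x_0)+1.\tag{2.3}$$

Fix a source $z=z_j$ whose cut locus in the first medium avoids $x_0$, and drop the index. We claim that its cut locus in the second medium also avoids $x_0$.

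By (a), $T(x)$ and $\tilde T(x)$ are the first times at which the two waves are singular at $x$. Hence $T=\tilde T$ near $x_0$ on $\{f\ge0\}$. Let $\sigma$ be a unit speed minimizing $\tilde g_P$-geodesic from $z$ to $x_0$, extended past $x_0$. The media agree to infinite order at $x_0$, so $(f\circ\sigma)''>0$ there. Thus $f(\sigma(t))>0$ for $t$ close to $T(x_0)$ on at least one side.

By Lemma 2.2, $\operatorname{WF}(u_z)$ is conormal to $\{t=T(x)\}$ near $(T(x_0),x_0)$. For $t$ as above, (a) and (2.3) therefore give $\dot\sigma(t)=\operatorname{grad}_{g_P}T$. The same identity holds at time $t$ for all nearby geodesics from $z$. Consequently, every normal Jacobi field $Y$ along $\sigma$ with $Y(0)=0$ satisfies $Y'(t)=(\operatorname{Hess}T)Y(t)$. Letting $t\to T(x_0)$ shows that $\sigma$ is unique and that $x_0$ is not conjugate to $z$. This proves the claim.

Lemma 2.2 now applies to both media. By (2.3) and (H2), the resulting front solutions satisfy the hypotheses of Theorem 2.3. That theorem contradicts $x_0\in\mathcal K$, and Theorem 1.1 follows.

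### 2.3. Organization of the paper

It remains to prove Theorem 2.3. Section 3 computes the difference of two front solutions on the front. Section 4 contains the weighted estimates, and Section 5 bounds the high frequencies. The boundary terms are cancelled in Section 6.

## 3. The difference of two front solutions

Assume the hypotheses of Theorem 2.3. We discard the fronts with $\omega_j(x_0)\cdot\nabla f(x_0)=0$, as well as repeated directions. The remaining directions form a $4\varepsilon_0$-net. We usually omit the index $j$.

Write $A=P_0>0$ and $\Gamma=P_1/A$. The cases $k=-2,-1,0$ of (2.2) give $S_0=0$ and

$$2X\log A=-\Delta T,\qquad S_1=-A\Big(\frac{n_S\rho^{-3/2}}{n_S-n_P}(2n_P\nabla\mu-\nabla\rho)\times p,\ \ \rho^{-1/2}p\Big),\tag{3.1}$$

$$2X\Gamma=\frac{\Delta A}{A}+\frac{\Delta\rho}{2\rho}+\frac2\rho\big(\partial_p^2\mu-n_P\Delta\mu\big)+\Phi.\tag{3.2}$$

Here $\Phi$ is a smooth function of $p$, $n_P$ and the 1-jets of $\rho,\mu$. The notation $\partial_p^kg$ stands for $\nabla^kg(p,\dots,p)$, so no derivative falls on $p$.

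Define

$$m=(\nu,a,b)=(n_P-\tilde n_P,\ \rho-\tilde\rho,\ \mu-\tilde\mu),$$

$$\theta=T-\tilde T,\qquad\alpha=\log(A/\tilde A),\qquad\gamma=\Gamma-\tilde\Gamma,\qquad w=(w_P,w_S)=\partial_s(W-\tilde W).$$

All these functions are smooth and vanish where $f\ge0$. Our aim is to show that $m=0$ near $x_0$.

We write $O_k(g,g',\dots)$ for a sum of differential operators of order at most $k$ applied to $g,g',\dots$. Their coefficients are fixed smooth functions, which may depend on both media and both front solutions. Finally, set $\bar X=\frac12(\nabla T+\nabla\tilde T)\cdot\nabla$ and

$$L=(\mathbf n-n_P)\partial_s^2+2X\partial_s-\Delta,\qquad \mathcal C(\xi,p)=\Big(\frac{n_S\rho^{-3/2}}{n_S-n_P}\,\xi\times p,\ 0\Big),$$

$$\mathcal E(p)=-\frac14\Delta^2\nu+\frac1{2\rho}\partial_p^2\Delta a-\frac{2n_P}{\rho}\partial_p^2\Delta b+\frac2\rho\partial_p^4b .$$

The symbol of $\mathcal E$ is the pressure-to-pressure radiation pattern familiar from seismology [24].

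**Lemma 3.1.** *We have*

$$2\bar X\theta=\nu,\qquad2X\Delta\theta=\Delta\nu+O_2(\theta),\qquad2X\alpha=-\Delta\theta+O_1(\theta),\tag{3.3}$$

$$2X^3\gamma=\mathcal E(p)+O_2(\Delta\theta,\alpha)+O_3(\theta,a,b).\tag{3.4}$$

*On $s=0$,*

$$\begin{aligned}
w_P&=A\gamma+O_0(\alpha),\\
w_S&=A\,\mathcal C(\nabla a,p)+O_1(\theta,b)+O_0(a,\alpha),\\
\partial_sw_S&=-2(n_S-n_P)^{-1}Xw_S+O_2(\theta,b)+O_1(a,\alpha)+O_0(\gamma).
\end{aligned}\tag{3.5}$$

*For $s\ge0$,*

$$Lw=O_1(w)+F,\qquad F=O_0(\Delta a)+O_1(a)+O_2(\theta,b).\tag{3.6}$$

*Proof.* Subtracting the eikonal equations gives $2\bar X\theta=\nu$. In particular $\nu=O_1(\theta)$. The same equation can be written as $2X\theta=\nu+|\nabla\theta|^2$. Apply $\Delta$, and regard $\nabla\Delta\theta$ as a coefficient in the term $2\nabla\theta\cdot\nabla\Delta\theta$. This gives the second identity in (3.3). The third follows from (3.1).

By (3.3), $4X^2\alpha=-\Delta\nu+O_2(\theta)$. Moreover,
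$$[X^2,\Delta]\alpha=O_2(X\alpha,\alpha),\qquad \Delta O_2(\theta)=O_2(\Delta\theta)+O_3(\theta).$$
It follows that

$$X^2\big(\Delta\alpha+O_1(\alpha)\big)=-\tfrac14\Delta^2\nu+O_2(\Delta\theta,\alpha)+O_3(\theta).$$

Subtracting the two versions of (3.2) gives

$$2X\gamma=\Delta\alpha+\frac{\Delta a}{2\rho}+\frac2\rho(\partial_p^2b-n_P\Delta b)+O_1(\alpha,\theta,a,b),$$

and applying $X^2$ proves (3.4).

The first two identities in (3.5) follow from $P_1=A\Gamma$ and (3.1). The third is the difference of the $S$-components of (2.2) with $k=0$. Finally, $\partial_sW$ solves the same system as $W$ in $s\ge0$. Subtracting the systems for the two media, and using the description of the coefficients of (2.1), we get (3.6). ∎

## 4. Weighted estimates

### 4.1. Notation

We argue by contradiction and assume that $x_0\in\operatorname{supp}m$. We work on a small ball $B=B(x_0,R)$ and on $[0,R)\times B$, with the weights

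$$\psi(x)=f(x)-\beta|x-x_0|^2+\delta_0,\qquad\varphi(s,x)=\psi(x)-\beta s^2+\kappa s,\qquad\kappa=K\tau^{-1/2}.$$

The positive constants $\beta$, $R$, $\delta_0$ are chosen small, in this order. Then $K\ge0$ is fixed, and finally $\tau\to\infty$. The constants in $\lesssim$ are independent of $K$ and $\tau$, while $C_K$ may depend on $K$. Set

$$\|g\|_k=\sum_{|\iota|\le k}\tau^{k-|\iota|}\|e^{\tau\psi}\partial_x^\iota g\|_{L^2(B)},\qquad|\!|\!|g|\!|\!|_k=\sum_{|\iota|\le k}\tau^{k-|\iota|}\|e^{\tau\varphi}\partial_{s,x}^\iota g\|_{L^2((0,R)\times B)}.$$

For a function of $(s,x)$, the norm $\|\cdot\|_k$ refers to its trace at $s=0$. Note that $\tau\|g\|_k\le\|g\|_{k+1}$, and that

$$\int_0^Re^{2\tau(\kappa s-\beta s^2)}\,ds\le C_K\tau^{-1/2}.\tag{4.1}$$

Since $\psi(x_0)>0$, we have $\|m\|_0\ge1$ for large $\tau$. On the other hand, $\varphi\le-c<0$ on the part of $\{f\le0\}$ where $|x-x_0|\ge R/2$ or $s\ge R/2$. Cutting off any function of Section 3 in that region produces an error $O(e^{-c'\tau})$ in each of our norms. We therefore apply estimates for compactly supported functions to these functions, and omit the resulting errors.

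We need two standard estimates:

$$\tau\|g\|_k\lesssim\|Xg\|_k,\qquad\|g\|_{k+2}\lesssim\tau^{1/2}\|\Delta g\|_k.\tag{4.2}$$

For $k=0$, the first follows by integrating $X(e^{2\tau\psi}g^2)$, since $X\psi\neq0$ on $\overline B$. It also holds for $\bar X$, and for the norms $|\!|\!|\cdot|\!|\!|_k$. For $k=0$, the second is Hörmander's elliptic Carleman estimate [9, Chapter VIII]. It applies because $\psi$ is strictly $g_P$-convex without critical points, and $n_P^{-1}\Delta$ has the principal part of the Laplacian of $g_P$. The cases $k>0$ follow by differentiation, the commutators being absorbed for large $\tau$.

### 4.2. A Carleman estimate behind the front

Let $n\in\{n_P,n_S\}$, and put $\mathsf d=n-n_P$ and $\eta=\nabla\psi$. Define

$$Q_n(p;v,\xi,y)=(p\cdot\eta)\big(|\xi|^2+\mathsf d\,y^2-\tau^2|\eta|^2v^2\big)-2(\eta\cdot\xi)(p\cdot\xi+\mathsf d\,y).$$

This is a quadratic form in $(\tau v,\xi,y)$ with bounded coefficients. It changes sign under $(p,y)\mapsto(-p,-y)$, and it is independent of $y$ when $n=n_P$.

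**Lemma 4.1.** *Let $g\in C_c^\infty([0,R)\times B)$ be real, and let $L_n=\mathsf d\,\partial_s^2+2X\partial_s-\Delta$. On $s=0$ put $v=e^{\tau\psi}g$, $y=e^{\tau\psi}\partial_sg$, and*

$$I_n(g)=\int n^{-1/2}Q_n(p;v,\nabla v,y)\,dx,$$

$$J_n(g)=\int n^{-1/2}\Big(e^{2\tau\psi}(Xg)^2+\mathsf d\,\nabla(e^{2\tau\psi}g)\cdot\nabla g\Big)dx.$$

*Then, with $c,C>0$ independent of $K$,*

$$c\tau|\!|\!|g|\!|\!|_1^2+\tau I_n(g)+K\tau^{1/2}J_n(g)\le C|\!|\!|L_ng|\!|\!|_0^2+C_K\big(\|g\|_1^2+\|\mathsf d\,\partial_sg\|_0^2\big).\tag{4.3}$$

*Proof.* Let $\langle\cdot,\cdot\rangle$, $D$ and $\Box$ be the scalar product, gradient and wave operator of the metric $-dt^2+n\,dx^2$. Then $n\Box-L_n$ has order one. Put $\ell=\tau\varphi$ and $v=e^\ell g$. We use the pointwise identity of Alexakis, Feizmohammadi and Oksanen [1, Lemma 5.3], taking their function $\tilde\sigma$ to be the constant $-c_0\tau$. After two squares are dropped, it gives

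$$\begin{aligned}\tfrac12(e^\ell\Box g)^2\ge{}&-c_0\tau\langle Dv,Dv\rangle+2\operatorname{Hess}\ell(Dv,Dv)\\&+\big(c_0\tau\langle D\ell,D\ell\rangle+2\operatorname{Hess}\ell(D\ell,D\ell)+O(\tau^2)\big)v^2+\operatorname{div}\mathcal B,\end{aligned}$$

where

$$\mathcal B=-\big(2\langle D\ell,Dv\rangle+O(\tau)v\big)Dv+\big(\langle Dv,Dv\rangle-\langle D\ell,D\ell\rangle v^2\big)D\ell+O(\tau^2)v^2.$$

Choose $c_0>0$ so that $\operatorname{Hess}f\ge c_0\,n\,dx^2$. If $\varphi$ were equal to $f$, the terms before the divergence would be bounded below by $c\tau(|\partial v|^2+\tau^2v^2)$. This lower bound persists for small $\beta$ and large $\tau$.

The integral of $\operatorname{div}\mathcal B$ over $s>0$ equals $-\int_{s=0}\langle\mathcal B,Ds\rangle n^{3/2}dx$. In the coordinates $(s,x)$,

$$n\langle Dv,Dv\rangle=|\nabla v|^2-2v_sXv-\mathsf d\,v_s^2 .$$

Hence the leading part of $-\tau^{-1}n^2\langle\mathcal B,Ds\rangle$ at $s=0$ is

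$$(p\cdot\eta+\mathsf d\kappa)\Big(|\nabla v|^2+\mathsf d\,v_s^2-\tau^2\big(|\eta|^2-2\kappa\,p\cdot\eta-\mathsf d\kappa^2\big)v^2\Big)-2(\eta\cdot\nabla v-\kappa Xv)(Xv+\mathsf d\,v_s).$$

Substitute $v_s=y+\tau\kappa v$ and expand in $\kappa$. The constant term is $Q_n$. With $H=\tau(p\cdot\eta)v$, the coefficient of $\kappa$ is

$$(Xv+H+\mathsf d\,y)^2+(Xv-H)^2+\mathsf d\big(|\nabla v|^2-\tau^2|\eta|^2v^2\big)-2\mathsf d\,\tau v\,\eta\cdot\nabla v .$$

We drop the first square. The next two terms give $J_n(g)$, because

$$Xv-H=e^{\tau\psi}Xg,\qquad|\nabla v|^2-\tau^2|\eta|^2v^2=\nabla(e^{2\tau\psi}g)\cdot\nabla g .$$

The last term integrates to $O(\tau)\|g\|_0^2$. Since $\tau\kappa^2=K^2$, this term, the higher powers of $\kappa$ and the lower order part of $\mathcal B$ are all covered by the last term of (4.3). The first order operator $n\Box-L_n$ is absorbed on the left. ∎

For vector-valued $g$ we sum $I_n$ and $J_n$ over the components.

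### 4.3. A rough bound

**Lemma 4.2.** *For $i,l\ge0$ and $k\ge1$,*

$$\|W_i-\tilde W_i\|_l\lesssim\tau^{-i}\|m\|_{l+2i+2},\qquad|\!|\!|w|\!|\!|_k\le C_{K,k}\,\tau^{-k}\|m\|_{2k+4}.$$

*Proof.* By (3.3) and (4.2), $\|\theta\|_l\lesssim\|m\|_l$. Write $V_i=W_i-\tilde W_i$. From (2.2),

$$\begin{aligned}V_{i,S}&=O_1(V_{i-1})+O_2(V_{i-2})+O_2(\theta,m),\\ XV_{i,P}&=O_0(V_i)+O_2(V_{i-1})+O_2(\theta,m).\end{aligned}$$

The first bound follows by induction on $i$, using (4.2) and $\tau\|g\|_l\le\|g\|_{l+1}$.

For the second, apply (4.3) to $\tau^{k-1-|\iota|}\partial_{s,x}^\iota w$ for $|\iota|\le k-1$, and estimate all boundary terms by their absolute values. The commutators and the term $O_1(w)$ in (3.6) are absorbed. We get

$$|\!|\!|w|\!|\!|_k\le C_{K,k}\Big(\sum_{i=0}^k\|V_{i+1}\|_{k-i}+\|m\|_{k+1}\Big),$$

and the first bound finishes the proof. ∎

## 5. High frequencies

**Proposition 5.1.** *For every $k$ we have $\|m\|_k\le C_k\tau^{9k/8}\|m\|_0$.*

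*Proof.* Take $K=0$, and let $0<h\le\tau^{-9/8}$. We use the semiclassical calculus in $x$ with parameter $h$, see [25]. The symbols depend smoothly on the further parameter $\tau h$, which tends to zero.

Let $\chi\in C_c^\infty(B)$ be equal to one on $B(x_0,R/2)$. A hat denotes multiplication by $\chi e^{\tau\psi}/\|m\|_6$, or by $\chi e^{\tau\varphi}/\|m\|_6$ for functions of $(s,x)$. By Lemma 4.2, all hatted functions below are bounded in $L^2$.

It suffices to show that $\hat m=O(h^\infty)$ microlocally near every $(x_1,\xi_1)$ with $\xi_1\ne0$, uniformly in $\tau$. Indeed, a dyadic decomposition then gives

$$\|m\|_k\lesssim\tau^{9k/8}\|m\|_0+\tau^{-M}\|m\|_6$$

for all $k$ and $M$, and the case $k=6$ removes the last term.

If $f(x_1)>0$ or $\psi(x_1)<0$, then $\hat m$ is bounded in $C^\infty$ near $x_1$ and there is nothing to prove. Otherwise $-\delta_0\le f(x_1)\le0$ and $|x_1-x_0|^2\le\delta_0/\beta$.

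*Step 1: choice of three fronts.* Let $\xi'=\xi_1/|\xi_1|$, and let $\eta'$ be the direction of $\nabla f(x_0)$. Let $\mathcal R$ be the reflection in the plane orthogonal to $\xi'$. For each $q\in\{\frac14,\frac12,\frac34\}$ there is $\omega\in\mathbb S^2$ with $|\omega\cdot\xi'|=q$ and $\mathcal R\omega\cdot\eta'\ge\frac14$. If $\varepsilon_0\le1/80$, we can therefore choose three fronts whose directions at $x_0$ satisfy

$$\big||\omega_j\cdot\xi'|-q\big|\le\tfrac1{20},\qquad\mathcal R\omega_j\cdot\eta'\ge\tfrac15,\tag{5.1}$$

one for each $q$. Fix one of them. We work in a small conic neighborhood of $(x_0,\xi_1)$ on which $X$ and $\bar X$ are elliptic. Its size is independent of $\xi_1$ and $\delta_0$.

*Step 2: a scalar equation.* Put $\mathsf D=hD_s-2i\tau h\beta s$, which is the conjugate of $hD_s$ by the weight, and let $Z=(\hat w_P,\hat w_S,\mathsf D\hat w_S)$. Microlocally, (3.6) becomes

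$$\mathsf DZ=\mathsf AZ+\mathsf F,$$

where $\mathsf A$ is a matrix operator of order zero that is independent of $s$. The source $\mathsf F$ is obtained from $h^2\hat F$ by an $s$-independent operator of order zero. Since $F$ depends on $s$ only through smooth coefficients, each application of $\mathsf D$ to $\mathsf F$ gains a factor $h$.

The principal symbol of $\mathsf A$ is block diagonal. At $\tau h=0$ its pressure block is

$$\sigma_P(x,\xi)=\frac{|\xi|^2}{2p\cdot\xi}\ne0,$$

and the eigenvalues of its shear block solve $(n_S-n_P)\sigma^2+2(p\cdot\xi)\sigma=|\xi|^2$. Since $n_S\neq n_P$, they differ from $\sigma_P$. Taylor's decoupling [23] therefore provides a row $\mathsf l=(1,0,0)+O(h)$ and a scalar operator $\mathsf a$ with $\mathsf l\mathsf A=\mathsf a\mathsf l+O(h^\infty)$. The principal symbol of $\mathsf a$ is $\sigma_P(x,\xi+i\tau h\nabla\psi)$. Using an asymptotic sum, set

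$$Y=\mathsf lZ+\sum_{k\ge0}\mathsf a^{-k-1}\mathsf D^k\mathsf l\mathsf F.$$

Then $(\mathsf D-\mathsf a)Y=O(h^\infty)$, that is,

$$\partial_sY=\big(ih^{-1}\mathsf a-2\tau\beta s\big)Y+O(h^\infty).\tag{5.2}$$

*Step 3: propagation from $\{f>0\}$.* Up to an error $O(\tau h)$, the Hamilton flow of $-\operatorname{Re}\mathsf a$ has velocity

$$\dot x=-\nabla_\xi\sigma_P=\frac{|\xi|^2}{2(p\cdot\xi)^2}\Big(p-\frac{2(p\cdot\xi)\xi}{|\xi|^2}\Big).$$

By (5.1), both $\dot x\cdot\nabla f$ and $\dot x\cdot\nabla\psi$ have a fixed positive lower bound. For small $\delta_0$, the trajectory from $(x_1,\xi_1)$ thus stays in our neighborhood until it enters $\{f>0\}$, at a time $s_1=O(\delta_0)$. There $Y=O(h^\infty)$, because $w$ and $F$ vanish.

Near this trajectory, the real part of the principal symbol in (5.2) is

$$\tau\big(\dot x\cdot\nabla\psi-2\beta s+O(\tau h)\big)\ge0.$$

Let $\mathsf b(s)$ be a microlocal cutoff transported by the flow, and let $\mathsf b_1(s)$ be a slightly larger one. The sharp Gårding inequality gives

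$$\frac d{ds}\|\mathsf bY\|_{L^2}^2\ge-C\|\mathsf bY\|_{L^2}^2-Ch\|\mathsf b_1Y\|_{L^2}^2-O(h^\infty).$$

We integrate backward from $s_1$ and iterate over nested cutoffs. This shows that $Y(0)=O(h^\infty)$ near $(x_1,\xi_1)$.

*Step 4: ellipticity.* Since $X$ and $\bar X$ are elliptic, Lemma 3.1 expresses each of

$$h^{-1}\hat\theta,\qquad\hat\alpha,\qquad h\hat\gamma,\qquad hZ(0),\qquad h^{-k}\mathsf D^k\mathsf F(0)$$

microlocally as an operator of order zero applied to $\hat m$. Hence $hY(0)=\mathsf B\hat m$, where $\mathsf B$ has the same principal symbol as $\hat m\mapsto hA\hat\gamma$. By (3.4), at $\tau h=0$ this symbol is a non-zero multiple of

$$(\nu,a,b)\mapsto-\frac14|\xi|^4\nu+(p\cdot\xi)^2|\xi|^2\Big(\frac a{2\rho}-\frac{2n_Pb}\rho\Big)+\frac2\rho(p\cdot\xi)^4b .$$

The three fronts in (5.1) give three distinct values of $(p\cdot\xi_1)^2$. The resulting $3\times3$ system is elliptic, since its determinant is a non-zero multiple of a Vandermonde determinant. Thus $\hat m=O(h^\infty)$ near $(x_1,\xi_1)$. ∎

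**Corollary 5.2.** *Let $K\geq0$ be arbitrary, let $g$ be a component of $w$, and let $0\le i\le2$. Then*

$$|\!|\!|X^ig|\!|\!|_2\le C_K\big(\tau^{1/3}|\!|\!|X^3g|\!|\!|_1+\|m\|_0\big).$$

*Proof.* Lemma 4.2 and Proposition 5.1 give $|\!|\!|w|\!|\!|_k\le C_{K,k}\tau^{5k/4+9/2}\|m\|_0$. By interpolation,

$$|\!|\!|X^ig|\!|\!|_2\le C_{K,k}\Big(\tau^{4/3}|\!|\!|X^ig|\!|\!|_1+\tau^{-4(k-2)/3}|\!|\!|w|\!|\!|_{k+2}\Big).$$

As $4/3>5/4$, the last term is $O(\|m\|_0)$ when $k$ is large. The first term is estimated by (4.2). ∎

## 6. Proof of Theorem 2.3

We measure the difference of the media by

$$N=\|\Delta^2\nu\|_1+\|\Delta a\|_3+\|b\|_5.$$

The second estimate in (4.2) gives

$$\|\Delta\nu\|_3+\|a\|_5\lesssim\tau^{1/2}N,\qquad\|\nu\|_5\lesssim\tau N.\tag{6.1}$$

In particular $1\le\|m\|_0\lesssim N$. Applying the first estimate in (4.2) to the three equations (3.3) in turn, we obtain

$$\|\theta\|_5\lesssim N,\qquad\|\Delta\theta\|_3+\|\alpha\|_3\lesssim\tau^{-1/2}N.\tag{6.2}$$

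### 6.1. Weights for the fronts

The following is a simple case of the existence of positive quadrature rules on the sphere, compare [13].

**Lemma 6.1.** *Let $\mathcal H$ be the space of restrictions to $\mathbb S^2$ of odd polynomials of degree at most $11$. If $\varepsilon_0$ is a sufficiently small absolute constant and $R$ is small, then there are smooth functions $c_j>0$ on $\overline B$ such that*

$$\sum_jc_j(x)H(\omega_j(x))=0\qquad\text{for all }H\in\mathcal H.$$

*Moreover, no non-zero $H\in\mathcal H$ vanishes at all the $\omega_j(x)$.*

*Proof.* Let $\pi_j>0$ be the areas of the Voronoi cells of the points $\omega_j(x_0)$. On $\mathcal H$, the form $\sum_j\pi_j(HH')(\omega_j(x))$ differs from the $L^2$ product by $O(\varepsilon_0)$. It is therefore positive definite, which proves the last claim.

The functional $H\mapsto\sum_j\pi_jH(\omega_j(x))$ has norm $O(\varepsilon_0)$, since odd functions have mean zero. Represent it by $H_x\in\mathcal H$ with respect to the above form. Then $c_j(x)=\pi_j\big(1-H_x(\omega_j(x))\big)$ has the required properties. ∎

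This fixes $\varepsilon_0$. For each front, define

$$G_j=(G_{j,P},G_{j,S})=c_j^{1/2}A_j^{-1}X_j^3w_j .$$

### 6.2. The boundary terms

**Lemma 6.2.** *On $s=0$ we have*

$$\begin{aligned}
\big\|G_{j,P}-\tfrac12c_j^{1/2}\mathcal E(p_j)\big\|_1&\lesssim\tau^{-1/2}N,\\
\big\|G_{j,S}-c_j^{1/2}\mathcal C(\partial_{p_j}^3\nabla a,p_j)\big\|_1&\lesssim N,\\
\big\|\partial_sG_{j,S}+2c_j^{1/2}(n_S-n_P)^{-1}\mathcal C(\partial_{p_j}^4\nabla a,p_j)\big\|_0&\lesssim N.
\end{aligned}$$

*Proof.* By (3.4), (6.1) and (6.2),
$$\|2X^3\gamma-\mathcal E(p)\|_1\lesssim\tau^{-1/2}N.$$
Thus $\|X^3\gamma\|_1\lesssim N$, and (4.2) gives $\|X^i\gamma\|_1\lesssim\tau^{-1}N$ for $i\le2$. By (3.3) and (6.2), $\|X^i\alpha\|_1\lesssim\tau^{-1/2}N$ for $i\le3$.

Now apply $X^3$ to (3.5). The first estimate follows at once. In the other two, the terms containing $\alpha$ or $\gamma$ have just been estimated. The remaining errors are bounded by $\|\theta\|_5+\|b\|_5+\|a\|_4\lesssim N$. ∎

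In particular,

$$\|G_{j,P}\|_1\lesssim N,\qquad\|G_{j,S}\|_1+\|\partial_sG_{j,S}\|_0\lesssim\tau^{1/2}N.\tag{6.3}$$

**Lemma 6.3.** *With each functional taken on the corresponding front,*

$$\Big|\sum_jI_{n_P}(G_{j,P})\Big|\lesssim\tau^{-1/2}N^2,\qquad\Big|\sum_jI_{n_S}(G_{j,S})\Big|\lesssim\tau^{1/2}N^2,\tag{6.4}$$

$$\sum_jJ_{n_P}(G_{j,P})\ge cN^2,\qquad J_{n_S}(G_{j,S})\ge-C\tau^{1/2}N^2.\tag{6.5}$$

*Proof.* Consider the arguments $(\tau v,\nabla v,y)$ of $Q_n$, omitting $y$ in the pressure case. By Lemma 6.2, each is $c_j^{1/2}$ times a polynomial in $p_j$ whose coefficients are independent of $j$, plus a remainder. Terms in which a derivative falls on $c_j$ or $p_j$ are placed in the remainder.

For the pressure component, the coefficients have $L^2$ norm $O(N)$ and the remainders have norm $O(\tau^{-1/2}N)$. For the shear components, these norms are $O(\tau^{1/2}N)$ and $O(N)$.

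The polynomials for $\tau v$ and $\nabla v$ are even and of degree at most $4$. The polynomial for $y$ is odd and of degree $5$. Inserting them into $Q_n$ gives $c_j$ times an odd polynomial in $p_j$ of degree at most $11$. Since $p_j=n_P^{1/2}\omega_j$, the sum over $j$ vanishes pointwise by Lemma 6.1. Only terms containing a remainder survive, and (6.4) follows.

Next, $J_{n_P}(G_{j,P})$ is comparable to $\|X_jG_{j,P}\|_0^2$. Up to an error of norm $O(\tau^{-1/2}N)$, the function $2c_j^{-1/2}X_jG_{j,P}$ equals

$$-\frac14\partial_{p_j}(\Delta^2\nu)+\frac1{2\rho}\partial_{p_j}^3(\Delta a)-\frac{2n_P}\rho\partial_{p_j}^3\Delta b+\frac2\rho\partial_{p_j}^5b.\tag{6.6}$$

Regard (6.6), for all $j$, as a system of orders $1,3,5$ in the unknowns $\Delta^2\nu$, $\Delta a$, $b$. After conjugation by the weight, its symbol is evaluated at $\zeta=\xi+i\tau\nabla\psi$, and $|\zeta|$ is comparable to $|\xi|+\tau$.

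This symbol is injective for every $\zeta\in\mathbb C^3\setminus0$. Indeed, a vector in its kernel gives an odd polynomial of degree at most $5$ in $\omega\cdot\zeta$ that vanishes at every $\omega_j$. By Lemma 6.1, it vanishes on $\mathbb S^2$. Since $\omega\cdot\zeta$ takes infinitely many values, all three coefficients vanish, and so does the vector. The elliptic estimate with a large parameter now bounds $N$ by the sum of the $\|\cdot\|_0$ norms of (6.6). This proves the first inequality in (6.5).

For the second, it suffices to bound

$$\int n_S^{-1/2}\mathsf d\,\nabla(e^{2\tau\psi}g)\cdot\nabla g\,dx$$

for $g=G_{j,S}$. By Lemma 6.2, replacing $g$ by its leading part $g_0=O_4(a)$ changes the integral by $O(\tau^{1/2}N^2)$. Integrate by parts to produce $\Delta g_0=O_4(\Delta a)+O_5(a)$, and then once more to move a derivative off $O_4(\Delta a)$. The result is bounded by a constant times

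$$\|a\|_5\|\Delta a\|_3+\|a\|_4\|a\|_5\lesssim\tau^{1/2}N^2.\qquad∎$$

### 6.3. Conclusion of the proof

Apply $X^3$ to (3.6). The commutator $[L,X^3]$ is diagonal, and $[L,X^3]w=O_2(w,Xw,X^2w)$, so it is controlled by Corollary 5.2. By (4.2), the term $X^3O_1(w)$ is bounded by $C|\!|\!|G|\!|\!|_1$. Finally, (4.1), (6.1) and (6.2) give

$$|\!|\!|X^3F|\!|\!|_0\le C_K\big(\|\Delta a\|_3+\|a\|_4+\|\theta\|_5+\|b\|_5\big)\le C_KN.$$

Consequently, for each front,

$$\begin{aligned}
|\!|\!|L_{n_P}G_P|\!|\!|_0^2&\le C_K\tau^{2/3}|\!|\!|G_P|\!|\!|_1^2+C|\!|\!|G_S|\!|\!|_1^2+C_KN^2,\\
|\!|\!|L_{n_S}G_S|\!|\!|_0^2&\le C_K\tau^{2/3}|\!|\!|G_S|\!|\!|_1^2+C|\!|\!|G_P|\!|\!|_1^2+C_KN^2,
\end{aligned}$$

where $C$ is independent of $K$.

Add (4.3) for $G_{j,P}$ to $\Lambda/\tau$ times (4.3) for $G_{j,S}$, and sum over $j$. The interior terms on the left are

$$\sum_j\big(c\tau|\!|\!|G_{j,P}|\!|\!|_1^2+c\Lambda|\!|\!|G_{j,S}|\!|\!|_1^2\big).$$

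Fix $\Lambda$ large, independently of $K$. For large $\tau$, these terms absorb all interior norms of $G_j$ on the right. By (6.3) and Lemma 6.3, what remains is

$$cK\tau^{1/2}N^2\le C(1+\Lambda)\tau^{1/2}N^2+C_{K,\Lambda}N^2 .$$

Choose $K$ with $cK>C(1+\Lambda)+1$, and then let $\tau\to\infty$. Since $N>0$, this is a contradiction. Hence $m=0$ near $x_0$. As $n_P$, $\rho$ and $\mu$ determine $\lambda$, Theorem 2.3 is proved, and with it Theorem 1.1. ∎

## Appendix. Proof of Lemma 2.2

The third time primitive of $u_z$ has source $\frac12t_+^2\nabla\delta_z$. In the homogeneous medium, the corresponding solution is

$$\nabla\frac{(t-n_P^{1/2}|x-z|)_+^2}{8\pi(\lambda+2\mu)|x-z|}.$$

Away from $z$, its vector $U$ is polynomial in $s$ for $s\ge0$, and it has $P_0>0$.

Let $\mathcal N$ be the complement of the cut locus of $z$. The recursion (2.2) determines each $S_k$ algebraically from earlier coefficients, and gives a linear transport equation for each $P_k$ along the rays from $z$. Thus the coefficients of the homogeneous solution extend from a punctured neighborhood of $z$ to a solution of (2.2) on $\mathcal N\setminus\{z\}$, with $P_0>0$.

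By Borel's lemma there is $U^a$, supported in $\{t\ge T\}$, that has these Taylor coefficients and equals the homogeneous solution for $x$ near $z$. On $\mathbb R\times\mathcal N$ it solves the same system as $U$, up to a smooth error.

Let $\chi\in C_c^\infty(\mathcal N)$ be equal to one near the minimizing segment from $z$ to $x_0$. Then $U-\chi U^a$ vanishes for $t<0$ and solves (2.1) with a source that is smooth outside

$$\{(t,y):y\in\operatorname{supp}\nabla\chi,\ t\ge T(y)\}.$$

The minimizing segment is unique, so there is $\delta>0$ with $T(y)+\operatorname{dist}_{g_P}(y,x_0)\ge T(x_0)+\delta$ on $\operatorname{supp}\nabla\chi$. By the energy estimate for (2.1), disturbances travel no faster than pressure waves, and smooth sources give smooth solutions; see for instance [14]. Hence $U-\chi U^a$ is smooth near $(T(x_0),x_0)$ and vanishes for $t<T(x)$. Adding it to $U^a$ gives the required front solution. ∎
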